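\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\vac{\boldsymbol{1}}
\def\z{\mathrm z}
\def\w{\mathrm w}
\def\ii{\mathrm i}
\def\le{\leqslant}
\def\ge{\geqslant}
\DeclareMathOperator\wt{wt}
\DeclareMathOperator\Tr{Tr}

\begin{document}

\title[The central charge bounds the number of states]{The central charge bounds the number of states of a vertex algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cardy's formula describes the number of states of a chiral conformal field theory at high energy. We prove that, for every simple self-dual vertex algebra of CFT type, the same expression is an upper bound at all energies. In particular, the holomorphic vertex operator algebras of any given central charge $c$ have only finitely many characters. We also show that they are strongly generated in weights at most $c/4$, and that only finitely many of them are infinitesimally rigid. Unitarity is not assumed.
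\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In a chiral conformal field theory of central charge $c$, the number of states of energy at most $n$ grows like $\exp(2\pi\sqrt{cn/6})$. This is Cardy's formula \cite{C86}, a consequence of modular invariance. It concerns the limit $n\to\infty$ in a single theory, and says nothing about a fixed energy when the theory varies. For example, when $c=48$, adding a constant to the partition function respects modular invariance and changes the number of states of energy $2$ at will. One is led to ask: does the central charge bound the number of states of each energy?

A positive answer for rational theories is predicted by H\"ohn's conjecture \cite{H03} that every genus of vertex operator algebras is finite. For holomorphic vertex operator algebras, it is known when $c\le 40$. In that range the character is determined by the dimension of the weight one space, which is a reductive Lie algebra of rank at most $c$ by a theorem of Dong and Mason \cite{DM04}. To our knowledge, the question has been open for every $c\ge48$. Hellerman and Schmidt-Colinet \cite{HS11} obtained bounds for unitary non-chiral theories of total central charge below $48$ without relevant operators, and discussed the obstacles to going further. More recently, Henriques and Tener \cite{HT26} showed that the energy eigenspaces of a conformal net are finite dimensional, and Wang and Yang \cite{WY26} proved insertion estimates for unitary vertex operator algebras, with constants depending on the algebra.

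In this paper, we answer the question for all central charges. Our main result is the Boundedness Theorem \ref{TH}, by which every simple self-dual vertex algebra $V$ of CFT type satisfies
\begin{equation}\label{intro}
\sum_{m=0}^{n}\dim V_m\le \exp\Bigl(2\pi\sqrt{\frac{g\,n}{6}}\Bigr)
\qquad\text{for all }\, n\ge0 .
\end{equation}
Here $g$ is the asymptotic growth of $V$ (Definition \ref{growth}). For a strongly rational $V$ it is at most the effective central charge, and for a holomorphic $V$ it equals $c$. Thus Cardy's asymptotic expression is an upper bound at every energy, with no error term. We deduce that only finitely many characters occur when the conductor and the effective central charge are bounded (Corollary \ref{char}). We also bound the number of conserved currents in any compact unitary modular invariant theory, rational or not (Corollary \ref{curr}).

The method resembles that of Bakalov and Nikolov \cite{BN}. They recover a field on $\C^D$ from its restriction to a line through the origin, and their decisive step is a bound on poles derived from positivity. We carry out two similar steps in the configuration space $\C^k$. Place $k$ states of energy at most $n$ at fixed points, and probe them with $k$ further fields whose positions $\lambda\w$ move along a line. The result is a rational function of $\lambda$, and positivity of energy allows it at most $2k^2n$ poles. Hence it cannot vanish to order greater than $k^2n$ at both $0$ and $\infty$. Its Taylor coefficients at these two points factor through the energy eigenspaces of $V$, so the $k$ states can be reconstructed from data of energy at most $k^2n$. Letting $k\to\infty$ bounds the low energy spectrum by the high energy one.

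This reconstruction (Proposition \ref{rec}) is a quantitative form of nondegeneracy, a property introduced by Etingof and Kazhdan \cite{EK00} and proved for simple vertex operator algebras by Li \cite{L03}. A function of $\lambda$ of the same kind is used in \cite[Lemma 2.8]{WY26} to prove convergence. What is new here is the count of its zeros at both ends of the line, which gives the exact constant in \eqref{intro}.

In Sect.\ \ref{Se.5}, a similar count on the torus shows that a holomorphic vertex operator algebra is strongly generated in weights at most $c/4$. Together with \eqref{intro}, this implies that only finitely many of them have no first-order deformations. We do not prove H\"ohn's conjecture itself. In the holomorphic case, our results reduce it to the expected rigidity of these algebras.

\subsection*{Notation}
All vector spaces are over $\C$. For a graded space $V=\bigoplus_{n\ge0}V_n$, we write $V_{\le n}=V_0\oplus\dots\oplus V_n$, denote the projection onto $V_n$ by $\Pi_n$, and set $\wt a=n$ for $a\in V_n$. Points of $\C^k$ are denoted by $\z=(z_1,\dots,z_k)$ and $\w=(w_1,\dots,w_k)$.

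\section{Vertex Algebras and Their Correlation Functions}\label{Se.2}

This section fixes our hypotheses and collects the known facts that will be needed. General references are \cite{FHL93,K98}.

\subsection{Self-dual vertex algebras}

Let $V$ be a purely even M\"obius vertex algebra, with vacuum $\vac$, fields $Y(a,z)=\sum_m a_{(m)}z^{-m-1}$ and $\mathfrak{sl}_2$ generators $L_{-1},L_0,L_1$. Every vertex operator algebra is an example. We always assume that $V$ is of \textbf{CFT type}, i.e., its $L_0$-eigenspaces satisfy
\[
V=\bigoplus_{n\in\Z_{\ge0}}V_n,\qquad V_0=\C\vac,\qquad \dim V_n<\infty .
\]
For homogeneous $a$ and $b$, the product $b_{(m)}a$ has weight $\wt a+\wt b-m-1$.

\begin{definition}
We call $V$ \textbf{self-dual} if it has a nondegenerate symmetric bilinear form such that $(\vac,\vac)=1$, $(L_nu,v)=(u,L_{-n}v)$ for $n=0,\pm1$, and
\begin{equation}\label{inv}
\bigl(Y(a,z)u,v\bigr)=\bigl(u,Y(e^{zL_1}(-z^{-2})^{L_0}a,z^{-1})v\bigr).
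\end{equation}
\end{definition}

In this case distinct weight spaces are orthogonal and $L_1V_1=0$. A vertex operator algebra of CFT type is self-dual if and only if it is simple and $L_1V_1=0$ \cite{L94}. In particular, simple unitary vertex operator algebras are self-dual. Tensor products of self-dual algebras are self-dual.

\begin{lemma}\label{Blem}
If\/ $V$ is self-dual, then the bilinear form $B(a,b):=(\vac,Y(b,1)a)$ is nondegenerate on every $V_{\le n}$. For homogeneous $a$ and $b$, we have $b_{(\wt a+\wt b-1)}a=B(a,b)\vac$.
\end{lemma}

\begin{proof}
From \eqref{inv} and $Y(b,z)\vac=e^{zL_{-1}}b$, we get
\begin{equation}\label{Bform}
B(a,b)=\bigl(e^{L_1}a,\;e^{L_1}(-1)^{L_0}b\bigr).
\end{equation}
The operators on the right are invertible on $V_{\le n}$, which proves the first claim. The second one follows from the grading.
\end{proof}

\subsection{Pole bounds}\label{poles}

The matrix coefficients of $Y(a_1,z_1)\cdots Y(a_r,z_r)$ converge absolutely for $|z_1|>\dots>|z_r|>0$ to rational functions. The vacuum coefficient is the \textbf{correlation function} $\langle a_1(z_1)\cdots a_r(z_r)\rangle$. It has the following standard properties \cite[Sect.\ 3]{FHL93}.

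\begin{enumerate}
\item[$(a)$] \textit{Symmetry}: It is invariant under permutations of the pairs $(a_i,z_i)$, and its poles lie on the diagonals $z_i=z_j$.

\item[$(b)$] \textit{Operator product expansion}: Its Laurent expansion in $z_i$ about $z_j$ is obtained by replacing $a_i(z_i)a_j(z_j)$ with $\sum_m \bigl((a_i)_{(m)}a_j\bigr)(z_j)\,(z_i-z_j)^{-m-1}$.

\item[$(c)$] \textit{Pole bound}: For homogeneous $a_i,a_j$, the pole at $z_i=z_j$ has order at most $\wt a_i+\wt a_j$.
\end{enumerate}
Property $(c)$ follows from $(b)$, because $V$ has no states of negative weight.

\subsection{Strongly rational algebras}\label{srat}

A vertex operator algebra of CFT type is \textbf{strongly rational} if it is self-dual, rational and $C_2$-cofinite. Let $c$ be its central charge, let $M_0=V,M_1,\dots,M_r$ be its simple modules, and let $h_i$ be the lowest weight of $M_i$. The \textbf{effective central charge} is $\tilde c=c-24\min_ih_i\ge c$. The \textbf{characters} are
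\[
\chi_i(\tau)=\Tr_{M_i}q^{L_0-c/24},\qquad q=e^{2\pi\ii\tau},
\]
and $\chi_0$ is called the character of $V$.

By Zhu's theorem \cite{Z96}, the $\chi_i$ are holomorphic on the upper half-plane and their span is invariant under $\mathrm{SL}_2(\Z)$. The numbers $h_i-c/24$ are rational, and their least common denominator $N$ is the \textbf{conductor}. Dong, Lin and Ng \cite[Theorem I]{DLN15} proved that each $\chi_i$ is invariant under the principal congruence subgroup $\Gamma(N)$.

A \textbf{genus} consists of the strongly rational algebras with a given central charge and a given modular tensor category of modules. The category determines the $h_i$ modulo $\Z$, so $N$ is constant on a genus. We call $V$ \textbf{holomorphic} if it is its own only simple module. Then $\tilde c=c$, and $c$ is a positive multiple of $8$, apart from the case $V=\C$, which we exclude.

\section{Restriction of Correlation Functions to a Line}\label{Se.3}

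Throughout this section, $V$ is self-dual and $k\ge1$, $n\ge0$ are fixed integers. We show that a tensor in $(V_{\le n})^{\otimes k}$ can be reconstructed from a vector in $V_{\le k^2n}$ and a linear functional on that space.

\subsection{Probing a tensor}

Let $\mathcal D=\{\z\in\C^k: |z_1|>\dots>|z_k|>0\}$. For $\z\in\mathcal D$ and $x=a_1\otimes\dots\otimes a_k$, define $\alpha^{\z}_m(x)\in V_m$ and $\beta^{\z}_m(x)\in V_m^*$ by
\begin{align*}
\alpha^{\z}_m(x)&=\Pi_m\,Y(a_1,z_1)\cdots Y(a_k,z_k)\vac,\\
\beta^{\z}_m(x)(u)&=\bigl(\vac,\,Y(a_1,z_1)\cdots Y(a_k,z_k)u\bigr),\qquad u\in V_m .
\end{align*}
From now on we fix $\z\in\mathcal D$. For a second tensor $y=b_1\otimes\dots\otimes b_k$, consider the rational function
\[
R_{x,y}(\w)=\bigl\langle a_1(z_1)\cdots a_k(z_k)\,b_1(w_1)\cdots b_k(w_k)\bigr\rangle .
\]
All three definitions extend linearly to $x\in V^{\otimes k}$.

\begin{lemma}\label{probe}
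For every non-zero $x\in(V_{\le n})^{\otimes k}$, there are homogeneous $b_1,\dots,b_k\in V_{\le n}$ such that $R_{x,y}\ne0$.
\end{lemma}

\begin{proof}
Write $x=\sum_h x_h$ with $x_h\in V_{h_1}\otimes\dots\otimes V_{h_k}$. Among the $h$ with $x_h\neq0$, choose one for which $h_1+\dots+h_k$ is maximal. By Lemma \ref{Blem}, there are $b_i\in V_{d_i}$ with $d_i\le n$ such that $B^{\otimes k}(x_h,y)\ne0$.

Near $\w=\z$, the function $R_{x,y}$ has poles only along $w_i=z_i$. We compute its Laurent coefficient at $\prod_i(w_i-z_i)^{-h_i-d_i}$. By Sect.\ \ref{poles}$(b)$, this amounts to applying $(b_i)_{(h_i+d_i-1)}$ to the $i$-th tensor factor of $x$, for every $i$, and then taking the correlation function at $\z$. The $i$-th operator lowers the weight by $h_i$. Hence a component $x_{h'}$ contributes only if $h'_i\ge h_i$ for all $i$, and then $h'=h$ by maximality. The coefficient is therefore $B^{\otimes k}(x_h,y)\neq0$.
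\end{proof}

\subsection{The two ends of the line}

Let $b_1,\dots,b_k\in V_{\le n}$ be homogeneous of total weight $d$, and let $\w\in\mathcal D$. For $x\in(V_{\le n})^{\otimes k}$, we restrict $R_{x,y}$ to the line through $\w$ and set
\begin{equation}\label{G}
G(\lambda)=\lambda^{d}\,R_{x,y}(\lambda\w).
\end{equation}

\begin{lemma}\label{ends}
The rational function $G$ has at most $2k^2n$ poles in $\C\setminus\{0\}$, counted with multiplicity. Moreover,
\begin{align}
G(\lambda)&=\sum_{m\ge0}\lambda^{m}\;\beta^{\z}_m(x)\bigl(\alpha^{\w}_m(y)\bigr)&&\text{for small }|\lambda|,\label{G0}\\
G(\lambda)&=\sum_{m\ge0}\lambda^{-m}\,\beta^{\w}_m(y)\bigl(\alpha^{\z}_m(x)\bigr)&&\text{for large }|\lambda|.\label{Ginf}
\end{align}
\end{lemma}

\begin{proof}
By Sect.\ \ref{poles}$(c)$, the product
\[
R_{x,y}(\w)\prod_{i,j}(w_j-z_i)^{2n}\prod_{j<l}(w_j-w_l)^{2n}
\]
is a polynomial in $\w$. Hence $G(\lambda)\prod_{i,j}(\lambda w_j-z_i)^{2n}$ is a Laurent polynomial in $\lambda$, which proves the first claim.

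The grading gives
\[
\lambda^d\,Y(b_1,\lambda w_1)\cdots Y(b_k,\lambda w_k)
=\lambda^{L_0}\,Y(b_1,w_1)\cdots Y(b_k,w_k)\,\lambda^{-L_0}.
\]
For small $|\lambda|$, the radially ordered product has this operator to the right of the fields at $z_1,\dots,z_k$. For large $|\lambda|$, it stands to their left. In both cases the series converges absolutely, and its sum is $G(\lambda)$ by Sect.\ \ref{poles}$(a)$. Collecting terms by the weight $m$ between the two groups of fields gives \eqref{G0} and \eqref{Ginf}.
\end{proof}

\begin{proposition}\label{rec}
The linear map
\[
(V_{\le n})^{\otimes k}\to V_{\le k^2n}\oplus (V_{\le k^2n})^*,\qquad
x\mapsto\bigl(\alpha^{\z}_m(x),\beta^{\z}_m(x)\bigr)_{0\le m\le k^2n},
\]
is injective. In particular,
\begin{equation}\label{key}
(\dim V_{\le n})^k\le 2\dim V_{\le k^2n}.
\end{equation}
\end{proposition}

\begin{proof}
Suppose that $x\ne0$ lies in the kernel, and take $y$ from Lemma \ref{probe}. Since $\mathcal D$ is open, it contains a point $\w$ with all $w_j\ne z_i$ and $R_{x,y}(\w)\ne0$. Then $G(1)\ne0$. By \eqref{G0} and \eqref{Ginf}, $G$ vanishes to order at least $k^2n+1$ both at $0$ and at $\infty$. So $G$ is a non-zero rational function with at least $2k^2n+2$ zeros and at most $2k^2n$ poles on the Riemann sphere, which is impossible.
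\end{proof}

\section{The Boundedness Theorem}\label{Se.4}

We now turn \eqref{key} into a bound at every energy and derive its consequences.

\subsection{Formulation of the theorem}

\begin{definition}\label{growth}
For $t>0$, let $Z_V(t)=\sum_{n\ge0}(\dim V_n)\,e^{-tn}\in[1,\infty]$. The \textbf{growth} of $V$ is
\[
g(V)=\frac{6}{\pi^2}\,\liminf_{t\to0^+}\;t\log Z_V(t).
\]
\end{definition}

\begin{theorem}\label{TH}
Let\/ $V$ be a self-dual M\"obius vertex algebra of CFT type with finite growth $g=g(V)$. Then, for all $n\ge0$ and all\/ $t>0$,
\begin{equation}\label{main}
\dim V_{\le n}\le\exp\Bigl(2\pi\sqrt{\frac{g\,n}{6}}\Bigr),
\qquad
Z_V(t)\le\exp\Bigl(\frac{\pi^2g}{6\,t}\Bigr).
\end{equation}
If\/ $V$ is strongly rational, then $g\le\tilde c$.
\end{theorem}

\begin{remark}
The second inequality shows that the lower limit in Definition \ref{growth} is always a limit. For a holomorphic $V$, modular invariance reads
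\[
Z_V(t)=\exp\Bigl(\frac{\pi^2c}{6t}-\frac{ct}{24}\Bigr)\,Z_V\Bigl(\frac{4\pi^2}{t}\Bigr).
\]
Hence $g=c$, and the ratio of the two sides of that inequality tends to $1$ as $t\to0$. So it cannot be improved even by a constant factor.
\end{remark}

\begin{remark}
Self-duality cannot be omitted. Adjoin to the Heisenberg vertex algebra, as an ideal of square zero, $r$ copies of a Fock module of lowest weight $1$. The result has growth $1$ for every $r$, while $\dim V_1=r+1$.
\end{remark}

\subsection{Proof of the theorem}

Set $\gamma=\pi^2g/6$, and choose $s_j\to0^+$ with $s_j\log Z_V(s_j)\to\gamma$. Let $r\ge1$ and $W=V^{\otimes r}$. Then $W$ is self-dual and $Z_W=Z_V^{\,r}$. Applying \eqref{key} to $W$, we obtain
\[
(\dim W_{\le n})^k\le2\dim W_{\le k^2n}\le 2\,e^{sk^2n}\,Z_V(s)^r
\]
for all $k\ge1$ and $s>0$. Equivalently,
\[
\log\dim W_{\le n}\le\frac{\log2}{k}+(sk)\,n+r\,\frac{s\log Z_V(s)}{sk}.
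\]
Fix $t>0$, take $s=s_j$ and $k=\lceil t/s_j\rceil$, and let $j\to\infty$. Then $k\to\infty$ and $sk\to t$, so
\begin{equation}\label{micro}
\log\dim W_{\le n}\le tn+\frac{r\gamma}{t}.
\end{equation}
For $r=1$, the infimum of the right-hand side over $t$ is $2\sqrt{\gamma n}$. This is the first inequality in \eqref{main}.

The second one follows by the standard tensor power argument. For $t'>t$, Eq.\ \eqref{micro} gives
\[
Z_V(t')^r=\sum_{n\ge0}(\dim W_n)\,e^{-t'n}\le\frac{e^{r\gamma/t}}{1-e^{t-t'}}.
\]
Taking $r$-th roots and letting $r\to\infty$, we find $Z_V(t')\le e^{\gamma/t}$. Now let $t$ increase to $t'$.

Finally, let $V$ be strongly rational. By Zhu's theorem, $e^{ct/24}Z_V(t)=\chi_0(\ii t/2\pi)$ is a fixed linear combination of the $\chi_i(2\pi\ii/t)$. Each of these is $O(e^{\pi^2\tilde c/(6t)})$ as $t\to0$, and hence $g\le\tilde c$. This proves Theorem \ref{TH}. \qed

\subsection{Finiteness of characters}

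\begin{corollary}\label{char}
For any $N$ and $C$, the strongly rational vertex operator algebras with conductor $N$ and $\tilde c\le C$ have only finitely many distinct characters. In particular, this is true for the holomorphic algebras of a given central charge, and for the members of a given genus whose modules have non-negative weights.
\end{corollary}

\begin{proof}
By Sect.\ \ref{srat}, $\chi_0$ is a $\Gamma(N)$-invariant holomorphic function. Its expansion at any cusp is a linear combination of the $\chi_i$, so it contains no power of $q$ below $q^{-C/24}$. The functions with these properties form a finite-dimensional space, since they have bounded poles on a compact Riemann surface. Hence there is a number $K$, depending only on $N$ and $C$, such that each of them is determined by its coefficients of $q^{\rho}$ with $\rho\le K$.

The leading exponent $-c/24$ of $\chi_0$ thus lies in $\frac1N\Z\cap[-C/24,K]$, which leaves finitely many values for $c$. For each of them, $\chi_0$ is determined by the integers $\dim V_n$ with $n\le K+c/24$, and these are bounded by Theorem \ref{TH}. In the two special cases, $N$ is fixed and $\tilde c=c$.
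\end{proof}

\subsection{Conserved currents}

Consider a compact unitary two-dimensional conformal field theory with central charges $(c,\bar c)$ and a unique vacuum. We use only the following properties. The operators $L_0$ and $\bar L_0$ commute and are non-negative. The space $V=\ker\bar L_0$ of holomorphic currents is a simple unitary vertex operator algebra. The partition function
\[
\mathcal Z(t,\bar t)=\Tr\, e^{-t(L_0-c/24)-\bar t(\bar L_0-\bar c/24)}
\]
is finite for $t,\bar t>0$, and $\mathcal Z(t,\bar t)=\mathcal Z(4\pi^2/t,4\pi^2/\bar t)$.

\begin{corollary}\label{curr}
Such a theory has at most $\exp(2\pi\sqrt{cn/6})$ linearly independent holomorphic currents of spin at most $n$.
\end{corollary}

\begin{proof}
Since $L_0\ge0$, for $t\le2\pi$ we have
\[
e^{(tc+2\pi\bar c)/24}Z_V(t)\le\mathcal Z(t,2\pi)=\mathcal Z(4\pi^2/t,2\pi)
\le e^{(4\pi^2/t-2\pi)c/24}\,\mathcal Z(2\pi,2\pi).
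\]
Therefore $g(V)\le c$, and Theorem \ref{TH} applies.
\end{proof}

\section{Holomorphic Vertex Operator Algebras}\label{Se.5}

In this section, $V$ is holomorphic of central charge $c$. We first bound the weights of its generators. Then we deduce that all such algebras are described by points of a single finite-dimensional space.

\subsection{Strong generators}

A graded subspace \textbf{strongly generates} $V$ if $V$ is spanned by the vectors $a^1_{(m_1)}\cdots a^s_{(m_s)}\vac$ with all $a^i$ in this subspace and all $m_i\le-1$.

\begin{theorem}\label{gen}
A holomorphic vertex operator algebra of central charge $c$ is strongly generated by $V_{\le c/4}$.
\end{theorem}

Let $C_1(V)$ be the span of $L_{-1}V$ and of all $a_{(m)}b$ with $m\le-1$ and $\wt a,\wt b>0$. If $V_h\subseteq C_1(V)$ for all $h>d$, then $V_{\le d}$ strongly generates $V$ \cite{KL99}. We will verify this condition with the help of two lemmas.

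\begin{lemma}\label{van}
Let $h>2$, and let $u\in V_h$ be orthogonal to $C_1(V)$. Then $L_nu=0$ for all $n>0$. Furthermore, $\Pi_iY(u,1)\Pi_j=0$ whenever $i+j\le h$, unless $(i,j)$ is $(h,0)$ or $(0,h)$.
\end{lemma}

\begin{proof}
For $0<n<h$, we have $L_{-n}V_{h-n}\subseteq C_1(V)$ by definition. Also $L_{-h}\vac\in L_{-1}V$, because $h>2$. Hence $L_nu$ is orthogonal to $V_{h-n}$ for all $n>0$, so it is zero.

Let $a\in V_j$ and $b\in V_i$, with $i,j>0$ and $i+j\le h$. Skew-symmetry, $Y(u,1)a=e^{L_{-1}}Y(a,-1)u$, together with \eqref{inv} gives
\[
\bigl(b,Y(u,1)a\bigr)=\bigl(Y(e^{-L_1}(-1)^{L_0}a,-1)\,e^{L_1}b,\;u\bigr).
\]
This is a linear combination of terms $(a'_{(m)}b',u)$, where $a'=L_1^ra$, $b'=L_1^sb$ and $m=\wt a'+\wt b'-h-1\le-1$. Since $L_1V_1=0$, the vectors $a'$ and $b'$ are zero or have positive weight. So all these terms vanish.

If $j=0$, note that $Y(u,1)\vac=e^{L_{-1}}u$ has no component of weight below $h$. If $i=0$, then $(\vac,Y(u,1)a)=B(a,u)$ vanishes for $j<h$ by \eqref{Bform}.
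\end{proof}

We recall Zhu's results on torus correlation functions \cite{Z96} (see also \cite{MT03}). There is a second grading $V=\bigoplus_{n\ge0} V_{[n]}$ such that $V_{\le h}=V_{[h]}\oplus V_{\le h-1}$, and every Virasoro primary vector of weight $h$ lies in $V_{[h]}$. For $v\in V_{[l]}$, the function
\[
f_v(\tau)=\prod_{m\ge1}(1-q^m)^c\;\sum_{i\ge0}\Tr\bigl(\Pi_iY(v,1)\Pi_i\bigr)\,q^i
\]
is a holomorphic modular form for $\mathrm{SL}_2(\Z)$ of weight $l+c/2$. For $u,u'\in V_{[h]}$, set
\begin{equation}\label{F}
F=\prod_{m\ge1}(1-q^m)^c\;\sum_{i,j\ge0}\Tr\bigl(\Pi_iY(u,1)\Pi_jY(u',1)\Pi_i\bigr)\,q_1^{\,i}\,q_2^{\,j},
\end{equation}
where $q_1=qe^{\zeta}$ and $q_2=e^{-\zeta}$. This series converges for $|q_1|,|q_2|<1$. It extends to an elliptic function of $\zeta$ with poles only on the period lattice $2\pi\ii(\Z+\tau\Z)$. The coefficient of $\zeta^{-p}$ in its Laurent expansion is $f_v$ for some $v\in V_{[2h-p]}$.

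\begin{lemma}\label{ell}
Suppose that $F\neq0$. Then the homogeneous part of lowest degree of the power series $F(q_1,q_2)$ is a linear combination of the polynomials
\[
(q_1+q_2)^i(q_1-q_2)^j\qquad\text{with}\qquad 4i+3j\le 2h+\frac c2 .
\]
\end{lemma}

\begin{proof}
Put $\kappa=2h+c/2$. The coefficient of $\zeta^{-p}$ in $F$ is a modular form of weight $\kappa-p$. Consider the Weierstrass function of the period lattice,
\[
\wp=\frac1{12}+\sum_{m\ge1}\frac{m\,(q_1^m+q_2^m-2q^m)}{1-q^m},
\]
and give $\wp$ and $\wp'=\partial_\zeta\wp$ the weights $2$ and $3$. We remove the polar terms of $F$ one at a time, by subtracting expressions $f\,\wp^a(\wp')^b$ of total weight $\kappa$ with $f$ a modular form. Each step preserves the stated property of the Laurent coefficients. An elliptic function cannot have a single simple pole, so the remainder is a modular form of weight $\kappa$.

Thus $F$ is a polynomial of weight $\kappa$ in $\wp$, $\wp'$ and the Eisenstein series $E_4,E_6$. We eliminate $E_6$ by the Weierstrass equation, and replace $E_4$ by $Q=(144\wp^2-E_4)/24$. This yields
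\[
F=\sum_{4i+3j+2l=\kappa}c_{ij}\,Q^i(\wp')^j\wp^l,\qquad c_{ij}\in\C,\quad i,j,l\ge0 .
\]
Since $q=q_1q_2$, the parts of lowest degree of $Q$, $\wp'$ and $\wp$ are $q_1+q_2$, $q_1-q_2$ and $\frac1{12}$, respectively. The polynomials $(q_1+q_2)^i(q_1-q_2)^j$ are linearly independent, so no cancellation occurs among the terms with minimal $i+j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gen}]
Suppose that $V_h\not\subseteq C_1(V)$ for some $h>c/4$. Then $h>2$, and there is a non-zero $u\in V_h$ orthogonal to $C_1(V)$. By Lemma \ref{van}, $u$ is primary, so $u\in V_{[h]}$. Choose $u'\in V_{[h]}$ with $(u,u')\ne0$.

By the same lemma, the series \eqref{F} equals $A_1q_1^h+A_2q_2^h$ modulo terms of degree greater than $h$. Here $A_1=B(u,u')=(-1)^h(u,u')\neq0$ by \eqref{Bform}. In the variables $\sigma=q_1+q_2$ and $\rho=q_1-q_2$, we have
\[
2^h(A_1q_1^h+A_2q_2^h)=(A_1+A_2)\,\sigma^h+h(A_1-A_2)\,\sigma^{h-1}\rho+\cdots,
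\]
and at least one of the two displayed coefficients is non-zero. Lemma \ref{ell} now gives $4h-1\le2h+c/2$, i.e., $h\le c/4+1/2$. Since $c/4$ is an integer, this contradicts $h>c/4$.
\end{proof}

\subsection{Rigid algebras}

A \textbf{first-order deformation} of $V$ is a graded vertex algebra structure on $V\oplus\varepsilon V$ over $\C[\varepsilon]/(\varepsilon^2)$, with vacuum $\vac$, that reduces to the given one modulo $\varepsilon$ (cf.\ \cite{Hu14}). We call $V$ \textbf{rigid} if every such deformation is carried to the constant one by a map $1+\varepsilon\Phi$, where $\Phi$ preserves the grading. The \textbf{truncation} of $V$ is the collection of the products $a_{(m)}b$ for which $a$, $b$ and the product all have weight at most $c/2$.

\begin{theorem}\label{rigid}
A holomorphic vertex operator algebra of central charge $c$ is determined up to isomorphism by its character and its truncation. For each $c$, only finitely many isomorphism classes are rigid.
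\end{theorem}

\begin{proof}
First, the graded vertex algebra determines the conformal vector. Indeed, let $x=\omega-\omega'$ be the difference of two conformal vectors that define the same grading and make $V$ self-dual. Then $x_{(1)}=0$, and skew-symmetry gives $0=x_{(1)}\omega=2x-L_{-1}L_1x$. So $x=L_{-1}j$ with $j\in V_1$. The operator $-2j_{(1)}=x_{(2)}=L_1-L_1'$ vanishes on $V_1$. Hence $j=0$ by Lemma \ref{Blem}.

By Corollary \ref{char}, we may fix the underlying graded space $U$ and its vacuum. Let $X$ be the set of holomorphic structures of central charge $c$ on $U$. The truncations $\bar\nu$ of the $\nu\in X$ are points of a finite-dimensional vector space. Let $S$ be their Zariski closure. The group $\mathcal G=\prod_{1\le n\le c/2}\mathrm{GL}(U_n)$ acts on $S$.

Fix a homogeneous basis $\{a^i\}$ of $U_1\oplus\dots\oplus U_{c/4}$. By a \emph{word} we mean a product of modes $a^i_{(m)}$, and by its \emph{length} the sum of the weights of the $a^i$ in it. A \emph{monomial} is a word with all $m\le-1$ applied to $\vac$. Its length is at most its weight. Now fix $\mu\in X$. Using Theorem \ref{gen}, choose for each $n$ a set of monomials that is a basis of $U_n$ for the structure $\mu$.

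\smallskip
\noindent\emph{Step 1: vacuum expectation values.}
For $n\le c/2$, the chosen monomials depend polynomially on $\bar\nu$. They remain a basis wherever a certain polynomial $\delta$, with $\delta(\bar\mu)\ne0$, does not vanish. Let $A=\C[S][\delta^{-1}]$. Each $a^i_{(m)}a^j$ with $m\ge0$ is then an $A$-linear combination of monomials of length less than $\wt a^i+\wt a^j$.

The modes of a monomial are sums of words of the same length, and on each weight space the grading makes these sums finite. By the commutator formula, exchanging two adjacent modes in a word applied to $\vac$ therefore changes the result by an $A$-linear combination of shorter words applied to $\vac$. A non-empty word $W$ that preserves the weight contains a mode that does not raise it, and such a mode annihilates $\vac$. Moving it to the right and using induction on the length, we find $p_W\in A$ such that $W\vac=p_W(\bar\nu)\vac$ for all $\nu\in X$ with $\delta(\bar\nu)\neq0$.

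\smallskip
\noindent\emph{Step 2: structure constants.}
By Lemma \ref{Blem} and Theorem \ref{gen}, for the structure $\mu$ the words that lower the weight by $n$ span $U_n^*$. Choose a basis among them. Pairing it with the chosen monomials gives a square matrix over $A$, whose determinant $\delta_n$ is non-zero at $\bar\mu$. For any $\nu\in X$ with $(\delta\delta_n)(\bar\nu)\ne0$, the chosen monomials form a basis of $U_n$. Moreover, Cramer's rule expresses the coordinates of every vector $W\vac\in U_n$ by elements of $A[\delta_n^{-1}]$.

Consequently, each structure constant in the monomial bases is given, for all $\nu$ with $\bar\nu$ in a neighborhood of $\bar\mu$, by an element of the local ring $\mathcal O$ of $S$ at $\bar\mu$. In particular, $\bar\nu=\bar\mu$ implies $\nu\cong\mu$. This proves the first claim, and shows that non-isomorphic structures have truncations in distinct $\mathcal G$-orbits.

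\smallskip
\noindent\emph{Step 3: open orbits.}
We conclude by the classical argument for rigid Lie algebras \cite{NR67}. Each instance of the vacuum axioms or of the Borcherds identity is a polynomial relation among finitely many structure constants. It holds on a dense subset of a neighborhood of $\bar\mu$, and hence in $\mathcal O$. We obtain a graded vertex algebra over $\mathcal O$ that specializes to $\mu$. In a fixed basis of $U_{\le c/2}$, its truncation is given by the coordinate functions on $S$.

A tangent vector to $S$ at $\bar\mu$ is a homomorphism $\mathcal O\to\C[\varepsilon]/(\varepsilon^2)$, so it is the truncation of a first-order deformation of $\mu$. If $\mu$ is rigid, every such vector is tangent to the orbit $\mathcal G\bar\mu$. Then $S$ is smooth at $\bar\mu$ of the same dimension as this orbit, and so the orbit is open in $S$. Since $S$ has finitely many irreducible components, it contains only finitely many open orbits.
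\end{proof}

\begin{thebibliography}{DLN15}

\bibitem[BN]{BN} B.N. Bakalov and N.M. Nikolov, \emph{Reconstruction of vertex algebras in even higher dimensions}, arXiv preprint (2022), revised 2023.

\bibitem[C86]{C86} J.L. Cardy, \emph{Operator content of two-dimensional conformally invariant theories}, Nuclear Phys. B \textbf{270} (1986), 186--204.

\bibitem[DLN15]{DLN15} C. Dong, X. Lin and S.-H. Ng, \emph{Congruence property in conformal field theory}, Algebra Number Theory \textbf{9} (2015), 2121--2166.

\bibitem[DM04]{DM04} C. Dong and G. Mason, \emph{Rational vertex operator algebras and the effective central charge}, Int. Math. Res. Not. (2004), no.\ 56, 2989--3008.

\bibitem[EK00]{EK00} P. Etingof and D. Kazhdan, \emph{Quantization of Lie bialgebras, V: Quantum vertex operator algebras}, Selecta Math. \textbf{6} (2000), 105--130.

\bibitem[FHL93]{FHL93} I.B. Frenkel, Y.-Z. Huang and J. Lepowsky, \emph{On axiomatic approaches to vertex operator algebras and modules}, Mem. Amer. Math. Soc. \textbf{104} (1993), no.\ 494.

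\bibitem[HS11]{HS11} S. Hellerman and C. Schmidt-Colinet, \emph{Bounds for state degeneracies in 2D conformal field theory}, J. High Energy Phys. (2011), no.\ 8, 127.

\bibitem[HT26]{HT26} A.G. Henriques and J.E. Tener, \emph{A genus zero functorial CFT associated to the vacuum sector of a conformal net}, arXiv:2608.24437.

\bibitem[H03]{H03} G. H\"ohn, \emph{Genera of vertex operator algebras and three-dimensional topological quantum field theories}, Fields Inst. Commun. \textbf{39} (2003), 89--107.

\bibitem[Hu14]{Hu14} Y.-Z. Huang, \emph{First and second cohomologies of grading-restricted vertex algebras}, Comm. Math. Phys. \textbf{327} (2014), 261--278.

\bibitem[K98]{K98} V.G. Kac, \emph{Vertex algebras for beginners}, 2nd ed., Amer. Math. Soc., 1998.

\bibitem[KL99]{KL99} M. Karel and H. Li, \emph{Certain generating subspaces for vertex operator algebras}, J. Algebra \textbf{217} (1999), 393--421.

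\bibitem[L94]{L94} H. Li, \emph{Symmetric invariant bilinear forms on vertex operator algebras}, J. Pure Appl. Algebra \textbf{96} (1994), 279--297.

\bibitem[L03]{L03} H. Li, \emph{Simple vertex operator algebras are nondegenerate}, J. Algebra \textbf{267} (2003), 199--211.

\bibitem[MT03]{MT03} G. Mason and M.P. Tuite, \emph{Torus chiral $n$-point functions for free boson and lattice vertex operator algebras}, Comm. Math. Phys. \textbf{235} (2003), 47--68.

\bibitem[NR67]{NR67} A. Nijenhuis and R.W. Richardson, \emph{Deformations of Lie algebra structures}, J. Math. Mech. \textbf{17} (1967), 89--105.

\bibitem[WY26]{WY26} H. Wang and J. Yang, \emph{Strong locality and sharp insertion radii for unitary vertex operator algebras}, arXiv:2612.34460.

\bibitem[Z96]{Z96} Y. Zhu, \emph{Modular invariance of characters of vertex operator algebras}, J. Amer. Math. Soc. \textbf{9} (1996), 237--302.

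\end{thebibliography}

\end{document}
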